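\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\parskip \medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\err}{\mathrm{err}}

\begin{document}

\title{Sharp asymptotics for the critical density of\\ activated random walks on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the critical density $\mu_c$ of activated random walks with sleeping rate $\lambda$ on an arbitrary infinite vertex-transitive graph. We prove that $0<\mu_c<1$ for every $\lambda>0$, and we find the rates at which $\mu_c$ approaches $0$ and $1$. On $\Z^2$ we show that $\mu_c\sim\pi^{-1}\lambda\log(1/\lambda)$ as $\lambda\to0$ and $1-\mu_c\sim\pi/(\lambda\log\lambda)$ as $\lambda\to\infty$. Formulas of the same kind hold on every graph of superlinear growth. On $\Z$ we show that $1-\mu_c=e^{-2\lambda+O(\log\lambda)}$, and we identify the exponential rate on every graph of linear growth. The main tool is an exact determinantal formula for the probability that a finite system loses no particle.
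\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite, vertex-transitive graph with a fixed vertex $o$. In activated random walk (ARW) on $G$, each particle is either active or sleeping. An active particle jumps to a uniformly chosen neighbor at rate $1$ and, while alone on its vertex, falls asleep at rate $\lambda>0$. A sleeping particle stays put until the arrival of another particle wakes it. At time zero, each vertex independently carries one active particle with probability $\mu$ and is otherwise empty. The system \emph{fixates} if every vertex sees finitely many jumps, and is \emph{active} otherwise.

There is a critical density $\mu_c=\mu_c(\lambda)\in[0,1]$, nondecreasing in $\lambda$, such that ARW almost surely fixates for $\mu<\mu_c$ and is almost surely active for $\mu>\mu_c$ \cite{RS,ST}. Following \cite{DRS,RS}, Stauffer and Taggi \cite{ST} asked whether
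\begin{equation}\label{eq:question}
0<\mu_c<1\quad\text{for every $\lambda>0$ and every vertex-transitive graph.}
\end{equation}
We prove \eqref{eq:question} and describe $\mu_c$ for small and large $\lambda$. Let $(X_t)_{t\ge0}$ be discrete-time simple random walk from $o$, and set
$$
g(b)=\sum_{t\ge0}(1+b)^{-t-1}\,\PR(X_t=o),\qquad b\ge0 .
$$
Thus $g(0)<\infty$ exactly when $G$ is transient. On $\Z^2$ we have $g(b)\sim\pi^{-1}\log(1/b)$ as $b\to0$, and on $\Z$ we have $g(b)=(2b+b^2)^{-1/2}$. We say that $G$ has \emph{linear growth} if balls of radius $R$ have $O(R)$ vertices.

We begin with small $\lambda$. For transient graphs, the bound $\mu_c=O(\lambda^{1/4})$ of \cite{ST} was improved in \cite{Taggi,AFG,JKM}. Kaufman and Meisel \cite{KM} then proved that $\mu_c\sim g(0)\lambda$ for transient walks on $\Z^d$, and noted that their proof extends to unimodular graphs. They also proved that $\mu_c\ge\lambda g(\lambda)$. Among recurrent graphs, upper bounds were available for $\Z$ and $\Z^2$. On $\Z$ the order of $\mu_c$ is $\sqrt\lambda$ \cite{BGH,ARS}. On $\Z^2$, after \cite{FG,Hu}, the best upper bound was $\lambda\log^a(1/\lambda)$ for an unspecified $a$, due to Asselah, Forien and Gaudilli\`ere \cite{AFG}. Our first theorem gives the correct order on every graph, and the correct constant unless the growth is linear.

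\begin{theorem}\label{theo:small}
On every vertex-transitive graph, $\mu_c\to0$ as $\lambda\to0$, and
$$
\lambda g(\lambda)\le\mu_c\le\tfrac52\,\lambda g(\lambda)\quad\text{for all small enough }\lambda .
$$
If $G$ does not have linear growth, then $\mu_c\sim\lambda g(\lambda)$ as $\lambda\to0$. In particular, $\mu_c\sim\frac1\pi\lambda\log\frac1\lambda$ on $\Z^2$.
\end{theorem}

We turn to large $\lambda$. The inequality $\mu_c>0$ is known on all vertex-transitive graphs \cite{ST,Taggi}. The inequality $\mu_c<1$ is known on transient graphs \cite{Taggi}, on $\Z$ \cite{HRR} and on $\Z^2$ \cite{AFG}. For transient walks, $1-\mu_c\sim1/(g(0)\lambda)$ was proved in \cite{KM}. On $\Z^2$, the results of \cite{AFG,KM} place $1-\mu_c$ between $c/(\lambda\log^2\lambda)$ and $C/(\lambda\log\lambda)$. Our second theorem settles \eqref{eq:question} and closes this gap.

\begin{theorem}\label{theo:large}
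On every vertex-transitive graph, $0<\mu_c<1$ for all $\lambda>0$. If $G$ does not have linear growth, then
$$
1-\mu_c\sim\frac1{\lambda\, g(1/\lambda)}\quad\text{as }\lambda\to\infty .
$$
In particular, $1-\mu_c\sim\frac{\pi}{\lambda\log\lambda}$ on $\Z^2$.
\end{theorem}

Graphs of linear growth behave differently. On $\Z$, it was known that $1-\mu_c\ge e^{-C\lambda}$ \cite{HRR} and that $1-\mu_c$ decays faster than any power of $\lambda$ \cite{KM}. Whether the decay is exponential was left open in \cite{KM}. A vertex-transitive graph of linear growth has an automorphism with finitely many orbits, all infinite (see \cite{IS} and \cite[Section 5]{Woess}). We can therefore identify $V$ with $\Z$ so that $x\mapsto x+\ell$ is an automorphism for some $\ell\ge1$. With these labels, put
$$
\sigma^2=\lim_{t\to\infty}t^{-1}\E(X_t-X_0)^2,\qquad \kappa=2/\sigma^2 .
$$

\begin{theorem}\label{theo:linear}
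If $G$ has linear growth, there are $c,C>0$ such that, for all large $\lambda$,
$$
c\,\lambda^{-1}e^{-\kappa\lambda}\le 1-\mu_c\le C\,\lambda^3e^{-\kappa\lambda}.
$$
In particular, $1-\mu_c=e^{-2\lambda+O(\log\lambda)}$ on $\Z$.
\end{theorem}

\begin{remark}
The new content of these theorems concerns recurrent graphs. For transient graphs the results are essentially those of \cite{KM}; we include short proofs that do not need unimodularity. Two constants remain undetermined, both for linear growth. We do not prove that $\mu_c/\sqrt\lambda$ converges as $\lambda\to0$, and we do not find the prefactor of $e^{-\kappa\lambda}$.
\end{remark}

Here is the idea of the proofs. Place one particle on each vertex of a finite set $K$, kill particles that leave $K$, and let $S$ be the set where particles finally sleep. The event $A\subset S$ forces the numbers of jumps made from the vertices of $A$ to solve a system of balance equations. The expected number of solutions is a minor of the Green matrix. This bounds $\PR(A\subset S)$, and a renewal argument yields an exact formula for $\PR(S=K)$; see Theorem~\ref{theo:det}. The bound gives the asymptotics for small $\lambda$. The formula gives the value at $\theta=0$ of $\E\theta^{|K\setminus S|}$, whose logarithmic derivative we control by the weak stabilization of \cite{ST}. This gives the asymptotics for large $\lambda$. The device of allowing sleep only on a prescribed set, and passing to the trace of the walk on that set, comes from Forien and Gaudilli\`ere \cite{FG}.

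Section~\ref{sec:DF} sets up the Diaconis--Fulton representation. Section~\ref{sec:weak} recalls weak stabilization and relates $\mu_c$ to finite systems. Section~\ref{sec:det} contains the determinantal formulas. Theorems~\ref{theo:small}, \ref{theo:large} and~\ref{theo:linear} are proved in Sections~\ref{sec:small}, \ref{sec:large} and~\ref{sec:linear}.

\section{Diaconis--Fulton representation}\label{sec:DF}

Throughout, $\N=\{0,1,\dots\}$ and
$$
p=\frac\lambda{1+\lambda},\qquad q=\frac1{1+\lambda}.
$$
Constants $c,C$ depend only on $G$. We write $P$ for the transition matrix of simple random walk, $\tau$ for its first return time, $B(x,R)$ for balls, and $M[A]$ for the principal submatrix of a matrix $M$ indexed by $A$.

Let $K$ be a finite set and let $Q$ be a substochastic matrix on $K$ with spectral radius less than $1$. Its Green matrix is $\Gamma=(I-Q)^{-1}$. When $K\subset V$, we take $Q=P[K]$ unless stated otherwise, and write $\Gamma^K$ for $\Gamma$.

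Each $x\in K$ carries \emph{jump instructions} $\xi_x(1),\xi_x(2),\dots$. Each of them sends a particle to $y$ with probability $Q(x,y)$, and kills it with the remaining probability. The vertex also carries Bernoulli$(p)$ \emph{marks} $\omega_x(0),\omega_x(1),\dots$. All these variables are independent. This is the representation of \cite{RS,ST} indexed by jumps: $\omega_x(i)=1$ means that a sleep instruction lies between the $i$th and $(i+1)$th jump instructions at $x$.

An \emph{odometer} is a vector $u\in\N^K$. For an initial configuration $\eta\in\N^K$, define
$$
a_x(u)=\#\{(y,i):1\le i\le u(y),\ \xi_y(i)=x\},\qquad \eta^u(x)=\eta(x)+a_x(u)-u(x).
$$
The vertex $x$ is \emph{stable} at $u$ if $\eta^u(x)\le\omega_x(u(x))$, and $u$ is \emph{stabilizing} if every vertex is stable. To \emph{topple} $x$ is to increase $u(x)$ by one. The toppling is \emph{legal} if $x$ was unstable. To \emph{walk a particle out} is to topple along its path, legally or not, until it is killed.

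\begin{lem}[Least action principle]\label{lem:lap}
Almost surely there is a smallest stabilizing odometer $m$. Every sequence of legal topplings from $0$ stays below $m$, and ends at $m$ if continued as long as possible. Adding particles or changing marks from $1$ to $0$ can only increase $m$.
\end{lem}
\begin{proof}
Walking all particles out gives a stabilizing odometer, of finite mean. Suppose that $u$ is stabilizing, $v\le u$ and $v(x)=u(x)$. Then $\eta^v(x)\le\eta^u(x)\le\omega_x(v(x))$, so $x$ is stable at $v$. Hence legal sequences stay below every stabilizing odometer, and all the claims follow.
\end{proof}

The final configuration $\eta^m$ is the indicator of a set $S\subset K$. When toppling, we read a jump instruction only when it is used, and we read the current mark $\omega_x(u(x))$ only when $x$ holds exactly one particle. Given the history, unread instructions and marks have their original law, and we call them \emph{fresh}. In a stable state, the current mark is $1$ at occupied vertices and fresh at empty ones.

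The first part of the next lemma is due to Levine and Liang \cite{LL}. The second is also known; see \cite{Forien}.

\begin{lem}\label{lem:stat}
The law $\pi_K$ of $S$ is the same for all $\eta\ge\one_K$. The same is true if the marks at some vertices are all set to $1$. Moreover, $\E|S|\le\E_{\pi_K}|S|$ for every $\eta$.
\end{lem}
\begin{proof}
If $\eta\ge\one_K$, the excess particles are never alone, so they can be walked out legally without reading any mark. This leaves $\one_K$ and fresh instructions. For general $\eta$, start from $\eta+\one_K$, walk the added particles out, and stabilize what remains. The resulting odometer is stabilizing and leaves a set with the law of $S$ under $\eta$. The smallest stabilizing odometer for $\eta+\one_K$ kills no more particles than this one.
\end{proof}

On $G$, let $\eta$ be Bernoulli$(\mu)$, and write $m_K,S_K$ for the system in a finite set $K\subset V$, with instructions and marks shared by all $K$. By Lemma~\ref{lem:lap}, $m_K$ increases to a limit $m_\infty$ as $K\uparrow V$. A vertex toppled infinitely often sends infinitely many particles to each neighbor. So, for any choice of marks, $m_\infty$ is almost surely finite everywhere or infinite everywhere.

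\begin{lem}[0--1 law \cite{RS,ST}]\label{lem:01}
Almost surely, $m_\infty$ is finite if $\mu<\mu_c$ and infinite if $\mu>\mu_c$.
\end{lem}

\section{Weak stabilization}\label{sec:weak}

To \emph{weakly stabilize} with respect to $W\subset K$ is to stabilize as if all marks on $W$ were $1$. The topplings made are legal for the true marks, no mark on $W$ is read, and a vertex of $W$ stays occupied once it is occupied. We say that $W$ is \emph{filled} if all its vertices are occupied at the end.

\subsection{Successive weak stabilizations}

The following procedure is from \cite{ST,Taggi}. Fix $x\in K$ and weakly stabilize with respect to $\{x\}$. As long as $x$ is occupied, topple it once and weakly stabilize again. Let $N$ be the number of these extra topplings, which we call \emph{chances}. Let $T_1,\dots,T_{N+1}$ be the sets of occupied vertices of $K\setminus\{x\}$ after the successive weak stabilizations, and put $T_*=T_{N+1}$. The whole procedure is a stabilization with all marks at $x$ set to $0$.

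The true marks at $x$ are independent of the procedure. If the first chance with mark $1$ is the $i$th, then $S=T_i\cup\{x\}$. If there is none, then $S=T_*$. Hence, for $F\ge0$,
\begin{equation}\label{eq:chances}
\E[F(S);x\notin S]=\E[q^NF(T_*)],\qquad
\E[F(S\setminus\{x\});x\in S]=\E\sum_{i=1}^Npq^{i-1}F(T_i).
\end{equation}
These identities remain valid if the marks at some other vertex are set to $1$.

\begin{lem}[\cite{ST,Taggi}]\label{lem:EN}
For every $\eta$, we have $\E N\le\Gamma(x,x)$.
\end{lem}
\begin{proof}
Let $m^0_\eta$ and $m^1_\eta$ be the odometers when the marks at $x$ are set to $0$ and to $1$. Then $N\le m^0_\eta(x)-m^1_\eta(x)$ and $m^0_\eta=m^1_{\eta+\delta_x}$. Walking the extra particle out first and using Lemma~\ref{lem:lap} gives $\E m^1_{\eta+\delta_x}(x)\le\Gamma(x,x)+\E m^1_\eta(x)$.
\end{proof}

The configurations after the successive weak stabilizations form a Markov chain. Let $r(T)$ be the probability that the configuration $T\cup\{x\}$ is followed by itself. Put $\gamma_t(x,y)=\sum_{s=1}^tP^s(x,y)$, so that $\sum_y\gamma_t(x,y)=t$. The next estimate is a form of the carpet argument of \cite{KM}.

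\begin{lem}\label{lem:return}
Let $Q=(1-\epsilon)P[K]$ with $0\le\epsilon<1$, and suppose that $B(x,t)\subset K$. Then
$$
1-r(T)\le\PR(\tau>t)+t(q+\epsilon)+\sum_{y\notin T\cup\{x\}}\gamma_t(x,y).
$$
\end{lem}
\begin{proof}
Follow the particle that leaves $x$. While it is in $T$ it is not alone, so it can move on legally. Suppose that it returns to $x$ within $t$ steps, without being killed and without leaving $T\cup\{x\}$. Then the configuration is again $T\cup\{x\}$. The weak stabilization is over if the new current marks at the visited vertices of $T$ equal $1$. There are at most $t$ of them, and they are fresh. A union bound concludes.
\end{proof}

\subsection{Criteria for bounding the critical density}

We call $(K_n)$ a \emph{F\o lner sequence} if, for each $R$, the proportion of $x\in K_n$ with $B(x,R)\subset K_n$ tends to $1$. On unimodular graphs, the first claim below follows from conservation of mass \cite{AGG}.

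\begin{lem}\label{lem:sub}
If $\mu<\mu_c$, then $\lim_{K\uparrow V}\PR(o\in S_K)\ge\mu$. For every F\o lner sequence,
$$
\mu_c\le\liminf_{n\to\infty}\E_{\pi_{K_n}}|S|/|K_n| .
$$
\end{lem}
\begin{proof}
Let $\mu<\mu_c$. Since $m_\infty$ is finite, $S_K$ converges locally to a set $S_\infty$. By transitivity, $\rho=\PR(x\in S_\infty)$ does not depend on $x$.

Let $h(y)$ be the probability that the walk from $y$ hits $o$ before leaving $B(o,R)$, with $h=0$ outside this ball, and let $L=\sum_yh(y)$. Then $L\to\infty$ as $R\to\infty$. Indeed, $h(y)$ increases to $1$ if $G$ is recurrent, and to $g(0)^{-1}\sum_tP^t(o,y)$ otherwise.

Fix $\delta\in(0,1)$ and put $\phi=1-\delta h$. We have $P\phi\le\phi$ off $o$, and $P\phi(o)\le\phi(o)/(1-\delta)$. Therefore
$$
(1-\delta)^{u(o)}\prod_{y\in K}\phi(y)^{\eta^u(y)}
$$
is a bounded supermartingale during the stabilization of $K\supset B(o,R)$. Its initial mean is at most $e^{-\delta\mu L}$. Using $\phi\ge(1-\delta)^h$ and letting $K\uparrow V$, we get
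$$
\E\,(1-\delta)^{m_\infty(o)+\sum_{y\in S_\infty}h(y)}\le e^{-\delta\mu L}.
$$
Take $\mu'<\delta\mu/|\log(1-\delta)|$. By Markov's inequality, the exponent on the left exceeds $\mu'L$ with probability tending to $1$ as $R\to\infty$. As $m_\infty(o)/L\to0$ and $\E\sum_{y\in S_\infty}h(y)=\rho L$, it follows that $\rho\ge\mu'$. Letting $\delta\to0$ gives $\rho\ge\mu$.

If $B(x,R)\subset K$, then $\PR(x\in S_K)\ge\rho-\PR(m_{B(x,R)}\ne m_\infty\text{ on }B(x,1))$, and the last term vanishes as $R\to\infty$. So $\liminf_n\E|S_{K_n}|/|K_n|\ge\mu$, and Lemma~\ref{lem:stat} gives the second claim.
\end{proof}

For lower bounds on $\mu_c$, we turn each jump instruction into a killing with probability $\epsilon>0$, independently, so that $Q=(1-\epsilon)P[K]$. We call this the \emph{killed system}. We write $\err$ for any quantity that vanishes when first $K\uparrow V$ and then $\epsilon\downarrow0$. The next lemma is a variant of a criterion of \cite{JKM}.

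\begin{lem}\label{lem:super}
Let $\mu>\mu_c$. In the killed system, for every vertex $x$ and every finite $W\subset V$,
$$
\PR(x\in S)\le\mu+\err,\qquad \PR(W\text{ is filled})\ge1-\err .
$$
\end{lem}
\begin{proof}
Let $v_K(x)$ be the expected odometer, extended by $0$ outside $K$. By Wald's identity and the symmetry of $P$,
$$
\PR(x\in S)=\mu+(1-\epsilon)Pv_K(x)-v_K(x),\qquad x\in K.
$$
At a maximum of $v_K$ this gives $v_K\le1/\epsilon$. As $K\uparrow V$, the function $v_K$ increases to a limit $v$, which is constant by transitivity. So $\PR(x\in S)\to\mu-\epsilon v\le\mu$.

Let $m^W$ be the limit, as $K\uparrow V$, of the odometers of weak stabilization with respect to $W$ when $\epsilon=0$. Suppose that, with positive probability, $m^W$ is finite and equals some $j\in\N^W$ on $W$. This event is independent of the marks on $W$. So with positive probability we also have $\omega_x(j(x))=1$ for all $x\in W$. Then $m^W$ restricted to any $K$ is stabilizing for the true marks, and $m_\infty\le m^W$. This contradicts Lemma~\ref{lem:01}.

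Thus $m^W$ is infinite. For a large $K_0$, the weak stabilization in $K_0$ topples every vertex of $W$ with probability close to $1$. It uses finitely many instructions, so the same holds in the killed system for small $\epsilon$. By monotonicity it then holds for all $K\supset K_0$. A vertex of $W$ that has toppled stays occupied.
\end{proof}

\section{Determinantal formulas}\label{sec:det}

In this section $K$ and $Q$ are general. For $A\subset K$, let $Q^A(x,y)$ be the probability that the chain started at $x\in A$ first returns to $A$ at $y$. The Green matrix of $Q^A$ is $\Gamma[A]$; in particular $\det\Gamma[A]>0$. With the empty determinant equal to $1$, define
$$
Z(K)=\sum_{B\subset K}\frac1{\lambda^{|B|}\det\Gamma[B]}.
$$

\begin{theorem}\label{theo:det}
If $S$ has law $\pi_K$, then
\begin{equation}\label{eq:full}
\PR(S=K)=1/Z(K),
\end{equation}
and, for every $A\subset K$,
\begin{equation}\label{eq:corr}
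\PR(A\subset S)\le p^{|A|}\det\Gamma[A].
\end{equation}
\end{theorem}

Both claims rest on the following count.

\begin{lem}\label{lem:count}
For every $\zeta\in\N^K$, we have $\sum_{u\in\N^K}\PR\big(u-a(u)=\zeta\big)=\det\Gamma$.
\end{lem}
\begin{proof}
Let $\zeta=0$. If $a(u)=u$, none of the instructions used is a killing. Hence $\PR(a(u)=u)$ is the coefficient of $\prod_xz_x^{u(x)}$ in $\prod_x(\sum_yQ(x,y)z_y)^{u(x)}$. MacMahon's master theorem \cite{Mac} states that this equals the coefficient of the same monomial in $1/\det(I-\mathrm{diag}(z)Q)$. Therefore
$$
\sum_us^{\sum_xu(x)}\,\PR(a(u)=u)=\frac1{\det(I-sQ)}
$$
as power series in $s$. The right side is analytic on a disc of radius greater than $1$, so we may set $s=1$.

For general $\zeta$, take $\eta=\zeta$ and set all marks to $0$. Every solution of $u-a(u)=\zeta$ is stabilizing, and $m$ is a solution. So the solutions are the vectors $m+v$, where $v\in\N^K$ solves $a(v)=v$ for the unused instructions. These are fresh, and the first case applies.
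\end{proof}

\subsection{Proof of the identity in Theorem~\ref{theo:det}}

\begin{proof}[Proof of \eqref{eq:full}]
Let $\eta=\one_K$ and $n=|K|$. Let $Y$ be the number of odometers $u$ such that $a(u)=u$ and $\omega_x(u(x))=1$ for all $x$. By Lemma~\ref{lem:count},
$$
\E Y=p^n\det\Gamma .
$$
Any such $u$ is stabilizing and kills no particle. So if $Y\ge1$, then $m$ kills no particle, and $S=K$. Conversely, if $S=K$, then $m$ is counted by $Y$.

Condition on a legal stabilization that ends with $S=K$. The odometers counted by $Y$ have the form $m+v$, where $a(v)=v$ for the unused instructions. The mark $\omega_x(m(x)+v(x))$ equals $1$ if $v(x)=0$, and is fresh otherwise. Hence
\begin{align*}
\E[Y\mid S=K]&=\sum_vp^{|\mathrm{supp}\,v|}\,\PR(a(v)=v)
=\sum_{B\subset K}q^{|B|}p^{n-|B|}\sum_{v:\,v=0\text{ on }B}\PR(a(v)=v).
\end{align*}
By Lemma~\ref{lem:count} for the matrix $Q[K\setminus B]$, the inner sum is $1/\det\big((I-Q)[K\setminus B]\big)$. By Jacobi's identity for complementary minors, this equals $\det\Gamma/\det\Gamma[B]$. Since $p/q=\lambda$, we obtain $\E[Y\mid S=K]=p^n\det\Gamma\cdot Z(K)$. Comparing with $\E Y$ proves \eqref{eq:full}.
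\end{proof}

We will also use the following consequence.

\begin{lem}\label{lem:noloss}
For every $A\subset K$, the stabilization of $\one_A$ kills no particle with probability at least $1/Z(K)$. This remains true if some marks are set to $1$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:lap}, the probability can only decrease if we use the original marks on $A$ and set all marks outside $A$ to $0$. We may then follow each particle that leaves $A$ until it returns to $A$ or is killed. The system seen on $A$ is ARW with matrix $Q^A$. By \eqref{eq:full}, it loses no particle with probability $\big(\sum_{B\subset A}\lambda^{-|B|}/\det\Gamma[B]\big)^{-1}\ge1/Z(K)$.
\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{theo:det}}

\begin{proof}[Proof of \eqref{eq:corr}]
Let $\eta=\one_K$. For $j\in\N^A$, let $m^j$ be the smallest odometer that equals $j$ on $A$ and makes every vertex of $K\setminus A$ stable. It is obtained by using the first $j(x)$ instructions at each $x\in A$ and then stabilizing $K\setminus A$. It does not depend on the marks on $A$.

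Let $j$ be the restriction of $m$ to $A$. Then $m^j\le m$. Lowering the odometer outside $A$ can only reduce the arrivals in $A$, so $m^j$ is stabilizing, and $m^j=m$. If $A\subset S$, it follows that $a_x(m^j)=j(x)$ and $\omega_x(j(x))=1$ for all $x\in A$. Hence
\begin{equation}\label{eq:sumj}
\PR(A\subset S)\le p^{|A|}\sum_{j\in\N^A}\PR\big(a_x(m^j)=j(x)\text{ for all }x\in A\big).
\end{equation}

For fixed $j$, we compute $m^j$ in two steps. First, emit $j(x)$ particles from each $x\in A$, and move them one at a time until they reach $A$ or are killed. The moves in $K\setminus A$ are legal, since each vertex there holds another particle. The vector of arrivals in $A$ has the law of $a^A(j)$, the arrival vector for the matrix $Q^A$. Second, stabilize $\one_{K\setminus A}$ in $K\setminus A$, using fresh instructions and marks. This sends to $A$ a vector $\zeta$ of particles that is independent of the first step, and whose law does not depend on $j$.

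The sum in \eqref{eq:sumj} is thus $\sum_j\PR(j-a^A(j)=\zeta)$. Conditioning on $\zeta$ and applying Lemma~\ref{lem:count} to $Q^A$ shows that it equals $\det\Gamma[A]$.
\end{proof}

\section{Proof of Theorem~\ref{theo:small}}\label{sec:small}

We use the following facts from \cite[Sections 5, 13 and 14]{Woess}. A recurrent vertex-transitive graph has linear or quadratic growth, and hence has a F\o lner sequence. In the linear case, the local limit theorem for periodic walks (see also \cite{KS}) gives $\PR(X_t=o)+\PR(X_{t+1}=o)\sim ct^{-1/2}$. Therefore $g(b)\sim c'b^{-1/2}$ as $b\to0$. In the quadratic case, $\PR(X_t=o)\le C/(t+1)$. Therefore $|g'(b)|\le C/b$, and
\begin{equation}\label{eq:slow}
g(b')\le g(b)\le g(b')+C\log(b'/b)\qquad\text{for }0<b\le b'.
\end{equation}

On any graph and for any finite $K\subset V$, the derivative of $\log\det(I+b\Gamma^K)$ in $b$ is the trace of $((1+b)I-P[K])^{-1}$, which is at most $|K|g(b)$. Hence
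\begin{equation}\label{eq:trace}
\sum_{B\subset K}b^{|B|}\det\Gamma^K[B]=\det(I+b\Gamma^K)\le\exp\Big(|K|\int_0^bg(s)\,ds\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theo:small}]
We first show, as in \cite{KM}, that
\begin{equation}\label{eq:lower}
\mu_c\ge\lambda g(\lambda)\ge p\qquad\text{for all }\lambda>0 .
\end{equation}
The second inequality is clear. As $\lambda g(\lambda)\le1$, we may assume that $\mu_c<1$. Take $\mu>\mu_c$ and consider the chances at $o$ in the killed system. By Lemma~\ref{lem:super}, $\PR(N\ge1)\ge1-\err$. Follow the particle that leaves $o$ at a chance. Whenever it lands on another vertex, it either has company or finds a fresh mark, so it moves on with probability at least $q$. If it returns to $o$, there is a further chance. So $\PR(N\ge i+1\mid N\ge i)\ge\E q^{\tau-1}-\err$. By \eqref{eq:chances} and Lemma~\ref{lem:super},
$$
\mu\ge p\sum_{i\ge0}(\E q^\tau)^i=p\sum_{t\ge0}q^t\,\PR(X_t=o)=\lambda g(\lambda).
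$$
This proves \eqref{eq:lower}. Note that $\lambda g(\lambda)\to0$ as $\lambda\to0$, because $\PR(X_t=o)\to0$.

If $G$ is transient, \eqref{eq:chances} and Lemma~\ref{lem:EN} give $\PR(o\in S_K)\le p\,\E N\le\lambda g(0)$. By Lemma~\ref{lem:sub}, $\mu_c\le\lambda g(0)\sim\lambda g(\lambda)$.

Now let $G$ be recurrent, and fix $s>0$. By \eqref{eq:corr}, \eqref{eq:trace} and $p\le\lambda$,
$$
\E_{\pi_K}(1+s)^{|S|}=\sum_{A\subset K}s^{|A|}\,\PR(A\subset S)\le\exp\Big(|K|\int_0^{s\lambda}g(b)\,db\Big).
$$
Jensen's inequality and Lemma~\ref{lem:sub} yield
$$
\mu_c\le\frac1{\log(1+s)}\int_0^{s\lambda}g(b)\,db .
$$
For quadratic growth and $s\le1$, the integral is at most $s\lambda\,(g(\lambda)+C\log(e/s))$ by \eqref{eq:slow}. Since $g(\lambda)\to\infty$, we get $\limsup_{\lambda\to0}\mu_c/(\lambda g(\lambda))\le s/\log(1+s)$, and we let $s\to0$. For linear growth, the integral is asymptotic to $2\sqrt s\,\lambda g(\lambda)$. We take $s=4$ and note that $4/\log5<5/2$.
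\end{proof}

\section{Proof of Theorem~\ref{theo:large}}\label{sec:large}

For an integer $t\ge1$, set
$$
\beta_t=\PR(\tau>t)+3t/\lambda .
$$

\begin{lem}\label{lem:beta}
If $G$ does not have linear growth, one can choose $t=t(\lambda)$ so that $\beta_t\le(1+o(1))/g(1/\lambda)$ as $\lambda\to\infty$.
\end{lem}
\begin{proof}
If $G$ is transient, take $t=\lceil\sqrt\lambda\rceil$ and recall that $\PR(\tau=\infty)=1/g(0)$. For quadratic growth, put $\bar g=g(1/\lambda)$, which tends to infinity and is $O(\log\lambda)$. Take $t=\lceil\lambda/\bar g^2\rceil$ and $b=\bar g^3/\lambda$. Then
$$
\PR(\tau>t)\big(1-(1+b)^{-t}\big)\le1-\E(1+b)^{-\tau}=\frac1{(1+b)g(b)} .
$$
Here $(1+b)^{-t}\to0$, and $g(b)\sim\bar g$ by \eqref{eq:slow}. Finally, $t/\lambda=o(1/\bar g)$.
\end{proof}

The next lemma converts \eqref{eq:full} into an upper bound on $\mu_c$.

\begin{lem}\label{lem:tilt}
Let $(K_n)$ be a F\o lner sequence, and put $z=\liminf_n|K_n|^{-1}\log Z(K_n)$. For all $t\ge1$ and $\theta\in(0,1)$,
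$$
(1-\mu_c)\log(1/\theta)\ge z-\frac\theta\lambda\min\{1,\beta_t\}.
$$
\end{lem}
\begin{proof}
Start from $\one_K$, let $H=K\setminus S$, and put $f(\theta)=\E\theta^{|H|}$. We claim that, for $\theta\in(0,1]$ and $x\in K$,
\begin{equation}\label{eq:hole}
\E[\theta^{|H|};x\in H]\le\frac\theta\lambda f(\theta),\qquad\text{and}\qquad
\E[\theta^{|H|};x\in H]\le\frac{\theta\beta_t}\lambda f(\theta)\ \text{ if }B(x,t)\subset K .
\end{equation}

Consider the chances at $x$, and note that $N\ge1$. The set $T_1$ is obtained by stabilizing with the marks at $x$ set to $1$. The set $T_*$ is obtained by setting them to $0$, or equivalently by setting them to $1$ and adding a particle at $x$. By Lemma~\ref{lem:stat}, $T_1$ and $T_*$ have the same law. Put $F(T)=\theta^{|K|-1-|T|}$ and $\Phi=\E F(T_1)=\E F(T_*)$. By \eqref{eq:chances},
\begin{equation}\label{eq:two}
f(\theta)\ge p\,\Phi,\qquad \E[\theta^{|H|};x\in H]=\theta\,\E[q^NF(T_*)]\le\theta q\,\Phi .
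\end{equation}
This gives the first bound in \eqref{eq:hole}. The same argument at $y\ne x$, in the system whose marks at $x$ are set to $1$, gives
\begin{equation}\label{eq:holeT}
\E[F(T_1);y\notin T_1]\le\frac\theta\lambda\Phi .
\end{equation}

With probability $r(T_1)$, the second weak stabilization reproduces the outcome of the first, and then $N\ge2$. By the Markov property,
$$
\E[F(T_*)\mid T_1]\ge\E[F(T_*);N=1\mid T_1]+r(T_1)\,\E[F(T_*)\mid T_1].
$$
Also $|T_*|\le|T_1|+1$, so $F(T_*)\le F(T_1)/\theta$. If $B(x,t)\subset K$, Lemma~\ref{lem:return} and \eqref{eq:holeT} now give
\begin{align*}
\E[F(T_*);N=1]&\le\E[(1-r(T_1))F(T_*)]\\
&\le(\PR(\tau>t)+tq)\,\Phi+\frac1\theta\sum_{y\ne x}\gamma_t(x,y)\,\E[F(T_1);y\notin T_1]\\
&\le(\PR(\tau>t)+2t/\lambda)\,\Phi .
\end{align*}
Hence $\E[q^NF(T_*)]\le q\,\E[F(T_*);N=1]+q^2\Phi\le q\beta_t\Phi$. With \eqref{eq:two}, this proves the second bound in \eqref{eq:hole}.

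Summing \eqref{eq:hole} over $x\in K=K_n$ shows that $(\log f)'\le(\min\{1,\beta_t\}/\lambda+o(1))|K_n|$ uniformly on $(0,1]$, as $n\to\infty$. On the other hand, $\log f$ is a convex function of $\log\theta$, so $\theta(\log f)'(\theta)\le f'(1)=\E|H|$. We have $f(1)=1$, and $f(0)=1/Z(K_n)$ by \eqref{eq:full}. Integrating the first bound on $(0,\theta)$ and the second on $(\theta,1)$, we obtain
$$
\log Z(K_n)\le\theta\big(\min\{1,\beta_t\}/\lambda+o(1)\big)|K_n|+\log(1/\theta)\,\E|H| .
$$
Lemma~\ref{lem:sub} gives $\limsup_n\E|H|/|K_n|\le1-\mu_c$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:large}]
Suppose that $G$ does not have linear growth.

\emph{Upper bound on $1-\mu_c$.} We may assume that $\mu_c<1$. Take $\mu>\mu_c$ and consider the chances at $o$ in the killed system. For $y\ne o$, apply \eqref{eq:chances} at $y$, with the marks at $o$ set to $1$. This gives
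\begin{equation}\label{eq:T1}
\PR(y\notin T_1)\le q+\PR\big(\text{weak stabilization with respect to $\{o,y\}$ leaves $y$ empty}\big).
\end{equation}
By Lemma~\ref{lem:super}, the last term and $\PR(N=0)$ are at most $\err$. Lemma~\ref{lem:return} then gives $\PR(N=1)\le\PR(\tau>t)+2tq+\err$. Thus
$$
1-\mu\le\E q^N+\err\le q\,\PR(N=1)+q^2+\err\le\beta_t/\lambda+\err .
$$
Letting $\mu\downarrow\mu_c$ and using Lemma~\ref{lem:beta}, we get $1-\mu_c\le(1+o(1))/(\lambda g(1/\lambda))$.

\emph{Lower bound for quadratic growth.} By the Cauchy--Schwarz inequality, for every $b>0$,
$$
\big(1+\sqrt{b/\lambda}\big)^{2|K|}=\Big(\sum_{B\subset K}(b/\lambda)^{|B|/2}\Big)^2\le Z(K)\sum_{B\subset K}b^{|B|}\det\Gamma^K[B].
$$
Put $\bar g=g(1/\lambda)$ and $b=1/(\lambda\bar g^2)$. By \eqref{eq:trace} and \eqref{eq:slow},
$$
z\ge2\log\Big(1+\frac1{\lambda\bar g}\Big)-\frac{\bar g+C\log(e\bar g^2)}{\lambda\bar g^2}=\frac{1-o(1)}{\lambda\bar g}.
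$$
For each $\theta\in(0,1)$, Lemmas~\ref{lem:beta} and~\ref{lem:tilt} give
$$
\liminf_{\lambda\to\infty}\lambda\bar g\,(1-\mu_c)\ge\frac{1-\theta}{\log(1/\theta)} .
$$
We let $\theta\uparrow1$.

\emph{Lower bound for transient graphs.} By \eqref{eq:lower}, $\mu_c>1-1/\lambda$. Take $\mu\in[1-1/\lambda,\mu_c)$, take $\epsilon=0$, and consider the chances at $o$. A vertex that is initially occupied is not left empty by a weak stabilization with respect to a set containing it. So $\PR(N=0)\le1/\lambda$, and $\PR(y\notin T_1)\le2/\lambda$ by \eqref{eq:T1}. On the event $B(o,t)\subset T_1\cup\{o\}$, Lemma~\ref{lem:return} gives $r(T_1)\ge\PR(\tau\le t)-tq$. Hence, for fixed $i$ and $t$,
$$
\PR(N\ge i)\ge\E[r(T_1)^{i-1};N\ge1]\ge\PR(\tau\le t)^{i-1}-o(1)\qquad\text{as }\lambda\to\infty,
$$
uniformly in $\mu$ and in $K\supset B(o,t)$. By Lemma~\ref{lem:EN},
$$
\sum_{i\ge1}\PR(N\ge i)\le g(0)=\sum_{i\ge1}\PR(\tau<\infty)^{i-1}.
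$$
Fix $\delta>0$, and apply the previous lower bound to sufficiently many indices $i\ne2$, with $t$ large. We find that $\PR(N\ge2)\le\PR(\tau<\infty)+\delta$ for all large $\lambda$, uniformly as above. Thus
$$
\PR(o\notin S_K)\ge q\,\PR(N\le1)\ge q\,(1/g(0)-\delta).
$$
By Lemma~\ref{lem:sub}, $1-\mu$ satisfies the same bound, and we let $\mu\uparrow\mu_c$.

This proves the asymptotic formula. Together with Theorem~\ref{theo:linear}, whose proof is given next, it shows that $\mu_c<1$ for large $\lambda$ on every graph. By monotonicity, $\mu_c<1$ for all $\lambda$. Finally, $\mu_c>0$ by \eqref{eq:lower}.
\end{proof}

\section{Proof of Theorem~\ref{theo:linear}}\label{sec:linear}

We start with a lower bound on $\mu_c$ that holds on every vertex-transitive graph.

\begin{lem}\label{lem:block}
For every finite nonempty $W\subset V$, we have $1-\mu_c\le(Z(W)-1)/|W|$.
\end{lem}
\begin{proof}
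We may assume that $\mu_c<1$. Take $\mu>\mu_c$ and consider the killed system in $K\supset W$. Let $Z_\epsilon$ be the value of $Z(W)$ for the matrix $(1-\epsilon)P[W]$, so that $Z_\epsilon\to Z(W)$ as $\epsilon\to0$. Call a state \emph{ready} if
\begin{itemize}
\item every vertex of $K\setminus W$ is stable, and every vertex of $W$ holds at most one particle;
\item each current mark on $W$ is fresh or known to be $1$.
\end{itemize}
Weak stabilization with respect to $W$ produces a ready state.

From a ready state we run a \emph{trial} by repeating the following step. If a vertex of $W$ holds two particles, topple it. Otherwise, read a fresh current mark at an occupied vertex of $W$, and topple that vertex if the mark is $0$. The trial succeeds if $W$ becomes stable, in which case the whole stabilization is over. It fails as soon as a particle leaves $W$ or is killed.

At the moment of a failure, $W$ has lost exactly one particle. Each of its vertices holds at most one particle, and no current mark on $W$ is known to be $0$. We then weakly stabilize with respect to $W$. This empties no vertex of $W$ and produces a new ready state, from which we run the next trial.

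All these topplings are legal. By Lemma~\ref{lem:noloss}, each trial succeeds with conditional probability at least $1/Z_\epsilon$. So the expected number of failures is at most $Z_\epsilon-1$. If the first weak stabilization fills $W$, then $|W\setminus S|$ is at most the number of failures. By Lemma~\ref{lem:super},
$$
(1-\mu)|W|\le\E|W\setminus S|+\err\le Z(W)-1+\err .\qedhere
$$
\end{proof}

From now on $G$ has linear growth, and $V=\Z$ with period $\ell$, as in the introduction. Edges then have bounded length. For any $U\subsetneq V$, let $\Gamma^U$ be the Green function of the walk killed on leaving $U$.

\begin{lem}\label{lem:res}
There is $C$ such that, for all vertices $x\ne y$ and all integers $a,b\ge1$,
$$
\Gamma^{V\setminus\{y\}}(x,x)\le\kappa|x-y|+C,\qquad
\frac1{\Gamma^{(x-a,x+b)}(x,x)}\le\frac1\kappa\Big(\frac1a+\frac1b\Big)\Big(1+\frac Ca\Big)\Big(1+\frac Cb\Big).
$$
\end{lem}
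\begin{proof}
Give the edge $\{v,w\}$ conductance $P(v,w)$. Then $\Gamma^U(x,x)$ is the effective resistance between $x$ and $V\setminus U$, and we use the Thomson and Dirichlet principles \cite[Chapter 2]{LP}.

Since $P$ is symmetric, the drift $\sum_wP(v,w)(w-v)$ sums to zero over a period. Solving a Poisson equation on $\Z/\ell\Z$ gives a harmonic function $\psi$ such that $\psi(v)-v$ is periodic. As $\psi(X_t)$ is a martingale, $\sigma^2$ is the average over a period of $\sum_wP(v,w)(\psi(w)-\psi(v))^2$. So the Dirichlet energy of $\psi$ per period is $\ell\sigma^2/2=\ell/\kappa$.

The flow $\kappa P(v,w)(\psi(w)-\psi(v))$ has no divergence, and its energy per period is $\kappa\ell$. Its flux across each cut $\{v\le k\},\{v>k\}$ is $1$. Indeed, by summation by parts, the energy of $\psi$ per period is $\ell/\kappa$ times this flux. Restrict the flow to the edges between $x$ and $y$, and correct it by bounded amounts on boundedly many edges near these two vertices. This gives a unit flow between $x$ and $y$ of energy at most $\kappa|x-y|+C$.

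For the second bound, let $D$ be the oscillation of $\psi(v)-v$. Suppose first that $a,b>2D$. Use the test function $\Lambda\circ\psi$, where $\Lambda$ is the tent function with peak $1$ at $\psi(x)$ and support $[\psi(x)-a+D,\psi(x)+b-D]$. It vanishes outside $(x-a,x+b)$, and its energy is at most $\kappa^{-1}(a^{-1}+b^{-1})+C(a^{-2}+b^{-2})$. If instead $\min\{a,b\}\le2D$, the bound holds for large $C$ because $\Gamma^U(x,x)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:linear}]
For $B=\{x_1<\dots<x_k\}\subset K$, taking successive Schur complements gives
\begin{equation}\label{eq:schur}
\det\Gamma^K[B]=\prod_{i=1}^k\Gamma^{K\setminus\{x_1,\dots,x_{i-1}\}}(x_i,x_i).
\end{equation}
We put $x_0=0$ and $a_i=x_i-x_{i-1}$.

\emph{Lower bound.} The sets $K_n=\{1,\dots,n\}$ form a F\o lner sequence. By \eqref{eq:schur} and Lemma~\ref{lem:res},
$$
\frac1{\lambda^k\det\Gamma^{K_n}[B]}\ge\prod_{i=1}^kw(a_i),\qquad w(a)=\frac1{\lambda(\kappa a+C)}.
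$$
Since $\sum_aw(a)=\infty$, there is $\alpha>0$ with $\sum_{a\ge1}w(a)e^{-\alpha a}=1$. Keep only the sets $B$ with $x_k=n$. Then $e^{-\alpha n}Z(K_n)$ is at least the probability that a renewal process with step law $w(a)e^{-\alpha a}$ visits $n$. This probability has a positive limit, so $z\ge\alpha$ in Lemma~\ref{lem:tilt}. Moreover,
$$
\lambda=\sum_{a\ge1}\frac{e^{-\alpha a}}{\kappa a+C}\ge\frac1\kappa\log\frac1\alpha-C',
$$
so $\alpha\ge\alpha_0:=e^{-\kappa(\lambda+C')}$. For large $\lambda$, Lemma~\ref{lem:tilt} with $\theta=\lambda\alpha_0/2$ gives
$$
1-\mu_c\ge\frac{\alpha_0}{2\log(2/(\lambda\alpha_0))}\ge c\,\lambda^{-1}e^{-\kappa\lambda}.
$$

\emph{Upper bound.} Let $W=\{1,\dots,n-1\}$. For $B\subset W$, put $b_i=n-x_i$ and $a_{k+1}=b_k$. The $i$th factor in \eqref{eq:schur} is at least $\Gamma^{(x_{i-1},n)}(x_i,x_i)$. We have $a_i+b_i=b_{i-1}$ and $b_i\ge a_{i+1}$, so Lemma~\ref{lem:res} gives
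$$
\frac1{\lambda^k\det\Gamma^W[B]}\le\prod_{i=1}^k\frac{b_{i-1}}{\kappa\lambda a_ib_i}\Big(1+\frac C{a_i}\Big)\Big(1+\frac C{a_{i+1}}\Big)\le\kappa\lambda n\prod_{i=1}^{k+1}v(a_i),
\qquad v(a)=\frac{(1+C/a)^2}{\kappa\lambda a}.
$$
There is $C_1$ such that $\rho:=\sum_{a=1}^nv(a)\le(\log n+C_1)/(\kappa\lambda)$ for all $n$. Choose $n=\lfloor e^{\kappa\lambda-C_1-1}\rfloor$, so that $\rho\le1-1/(\kappa\lambda)$.

Sets $B$ with $j-1$ points correspond to compositions $a_1+\dots+a_j=n$. One of the $j$ parts is at least $n/j$, and for that part $v\le(1+C)^2j/(\kappa\lambda n)$. Summing over the position of this part and the values of the others, we get
$$
Z(W)\le(1+C)^2\sum_{j\ge1}j^2\rho^{j-1}\le2(1+C)^2(\kappa\lambda)^3 .
$$
Since $|W|\ge ce^{\kappa\lambda}$ for large $\lambda$, Lemma~\ref{lem:block} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGG} G.~Amir and O.~Gurel-Gurevich. On fixation of activated random walks. \emph{Electron. Commun. Probab.} 15 (2010), 119--123.
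\bibitem{AFG} A.~Asselah, N.~Forien and A.~Gaudilli\`ere. The critical density for activated random walks is always less than 1. \emph{Ann. Probab.} 52 (2024). arXiv:2210.04779.
\bibitem{ARS} A.~Asselah, L.~T.~Rolla and B.~Schapira. Diffusive bounds for the critical density of activated random walks. \emph{ALEA} 19 (2022), 457--465.
\bibitem{BGH} R.~Basu, S.~Ganguly and C.~Hoffman. Non-fixation for conservative stochastic dynamics on the line. \emph{Comm. Math. Phys.} 358 (2018).
\bibitem{DRS} R.~Dickman, L.~T.~Rolla and V.~Sidoravicius. Activated random walkers: facts, conjectures and challenges. \emph{J. Stat. Phys.} 138 (2010), 126--142.
\bibitem{Forien} N.~Forien. A new proof of superadditivity and of the density conjecture for activated random walks on the line. arXiv:2502.02579.
\bibitem{FG} N.~Forien and A.~Gaudilli\`ere. Active phase for activated random walks on the lattice in all dimensions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024). arXiv:2203.02476.
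\bibitem{HRR} C.~Hoffman, J.~Richey and L.~T.~Rolla. Active phase for activated random walk on $\Z$. \emph{Comm. Math. Phys.} 399 (2023).
\bibitem{Hu} Y.~Hu. Active phase for activated random walk on $\Z^2$. arXiv:2203.14406.
\bibitem{IS} W.~Imrich and N.~Seifter. A note on the growth of transitive graphs. \emph{Discrete Math.} 73 (1988/89), 111--117.
\bibitem{JKM} M.~Junge, H.~Kaufman and J.~Meisel. Mean-field limit for activated random walk on the integer lattice. arXiv:2509.10616.
\bibitem{KM} H.~Kaufman and J.~Meisel. Asymptotic behavior of the critical density of activated random walk. arXiv:2512.00720.
\bibitem{KS} A.~Kr\'amli and D.~Sz\'asz. Random walks with internal degrees of freedom I. Local limit theorems. \emph{Z. Wahrsch. Verw. Gebiete} 63 (1983), 85--95.
\bibitem{LL} L.~Levine and F.~Liang. Exact sampling and fast mixing of activated random walk. \emph{Electron. J. Probab.} 29 (2024).
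\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.
\bibitem{Mac} P.~A.~MacMahon. \emph{Combinatory Analysis}, Vol.~I. Cambridge University Press, 1915.
\bibitem{RS} L.~T.~Rolla and V.~Sidoravicius. Absorbing-state phase transition for driven-dissipative stochastic dynamics on $\Z$. \emph{Invent. Math.} 188 (2012), 127--150.
\bibitem{ST} A.~Stauffer and L.~Taggi. Critical density of activated random walks on transitive graphs. \emph{Ann. Probab.} 46 (2018), 2190--2220.
\bibitem{Taggi} L.~Taggi. Active phase for activated random walks on $\Z^d$, $d\ge3$, with density less than one and arbitrary sleeping rate. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019). arXiv:1712.05292.
\bibitem{Woess} W.~Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.
\end{thebibliography}

\end{document}
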